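\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{THEOREM}{Theorem}[section]
\newtheorem{COROL}[THEOREM]{Corollary}
\newtheorem{LEMMA}[THEOREM]{Lemma}
\newtheorem{PROP}[THEOREM]{Proposition}
\newtheorem{CONJECTURE}[THEOREM]{Conjecture}
\theoremstyle{definition}
\newtheorem{DEF}[THEOREM]{Definition}
\theoremstyle{remark}
\newtheorem{REMARK}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\argmin}{arg\,min}

\title[Cluster Formation in Adhesion Dynamics]{Cluster Formation for Adhesion Dynamics \\ with Rough Gaussian Data in Any Dimension}
\author{Claude}
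\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the small-scale cluster structure of the adhesion model in $\R^d$ when the initial velocity is a Gaussian gradient field with Hurst exponent $H\in(0,1)$. Almost surely and at all times, the particles that have escaped every shock form a set of Hausdorff dimension $dH$, all of the mass lies in point clusters, and a bounded open region holds $m^{-H+o(1)}$ clusters heavier than $m$. This confirms the exponent proposed by Vergassola, Dubrulle, Frisch and Noullez, and extends one-dimensional theorems of Sinai and Molchan to every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The adhesion model}
Our subject is the inviscid limit of the $d$-dimensional Burgers equation with gradient data,
\begin{equation}\label{e:B}
\partial_t u+u\cdot\nabla u=\mu\Delta u,\qquad u(\cdot,0)=\nabla\Psi,\qquad \mu\to0^+ .
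\end{equation}
In cosmology it is called the \emph{adhesion model} \cite{GSS}. Particles travel freely until they meet a shock, and then gather into sheets, filaments and point masses. We refer to \cite{BK} for a survey.

By Hopf's formula \cite{Hopf}, $u(x,t)=(x-a)/t$, where the label $a$ minimizes $\Psi(a)+|a-x|^2/2t$. Equivalently, $a$ minimizes $A_t(a)-x\cdot a$, where
\[
A_t(a)=\tfrac12|a|^2+t\Psi(a).
\]
Let $A_t^{**}$ be the lower convex envelope of $A_t$. The \emph{Lagrangian map} and the \emph{mass distribution} are
\begin{equation}\label{e:rho}
X_t=\nabla A_t^{**},\qquad \rho_t(E)=|X_t^{-1}(E)|,
\end{equation}
with $|\cdot|$ denoting Lebesgue measure. For $d\ge2$ there are several ways to move matter inside shocks. Throughout, we use the geometric prescription \eqref{e:rho}, which is the one studied in \cite{VDFN,VB}.

\subsection{Scale-invariant data and the one-dimensional theory}
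The standard choice of $\Psi$ is the self-similar Gaussian field with spectral density $|\xi|^{-d-2-2H}$, which we construct in Section \ref{ss:gauss}. For $0<H<1$, the velocity has stationary increments and
\[
\mathbb{E}|\nabla\Psi(a)-\nabla\Psi(b)|^2=c|a-b|^{2H}.
\]
When $d=1$ it is a fractional Brownian motion. For $-1<H<0$, the potential is continuous but the velocity is only a distribution; white noise is the case $d=1$, $H=-\frac12$.

She, Aurell and Frisch \cite{SAF} observed numerically that, for $d=1$ and $H>0$, the Lagrangian map is a Devil's staircase. The labels not yet absorbed by a shock, called \emph{regular}, appeared to form a set of dimension $H$. The rigorous results closest to ours can be collected as follows.

\begin{PROP}\label{p:known}
Let $d=1$ and $t>0$. The following hold almost surely.
\begin{itemize}
\item[\textnormal{I.}] If $H=\frac12$, the regular labels have Hausdorff dimension $\frac12$ \textnormal{(Sinai \cite{Sinai})}.
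\item[\textnormal{II.}] If $0<H<1$, their dimension is at least $H$ \textnormal{(Handa \cite{Handa})}, and in fact equals $H$ \textnormal{(Molchan \cite{Molchan})}.
\item[\textnormal{III.}] If $H=-\frac12$, the shocks are locally finite \textnormal{(Groeneboom \cite{Gro}; Avellaneda and E \cite{AE})}.
\end{itemize}
\end{PROP}

For Brownian data, Bertoin \cite{Bertoin} also identified the law of the shock sizes. These works rest either on the Markov property or on persistence probabilities for a process with one time parameter. They leave two questions unanswered.
\begin{itemize}
\item For $d\ge2$, how large is the set of regular labels, and do sheets and filaments carry any mass apart from the point masses that lie on them?
\item How many small point masses are there? For $d\ge2$, the labels collected by a point mass form a convex body that may be arbitrarily elongated, so its mass is not determined by one length scale.
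\end{itemize}
To our knowledge, both have been studied only by simulation and heuristic argument \cite{VDFN,VB}.

\subsection{Terminology and notation for clusters}
A similar picture appears in the work of Leslie and Tan \cite{LT} on the one-dimensional Euler-alignment system. They read the clusters off the flat pieces of the convex envelope of a flux, and they test for clustering by comparing secant slopes of that flux. The connection is exact: for a uniform initial density on $[-\frac12,\frac12]$ and the constant communication protocol $1/t$, their flux is $A_t/t$ up to an additive constant. We adapt their notation. Put
\[
V(x,t)=\argmin_{a}\big(A_t(a)-x\cdot a\big),\qquad
L(x,t)=\argmin_{a}\big(A_t^{**}(a)-x\cdot a\big),
\]
and write $V(E,t)=\bigcup_{x\in E}V(x,t)$. We will see that $L(x,t)=\conv V(x,t)$.

\begin{DEF}[Clusters]
There is a \emph{cluster} at $x$ at time $t$ if $L(x,t)$ has positive measure. Its \emph{mass} is $\rho_t(\{x\})=|L(x,t)|$. For $D\subset\R^d$, let $N_{D,t}(m)$ be the number of clusters in $D$ with mass greater than $m$, and let $M_{D,t}(m)$ be the total mass of the remaining clusters in $D$.
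\end{DEF}

\begin{DEF}[Regular labels and skeleta]
The set of \emph{regular labels} is
\[
\Sigma_+(t)=\{a: L(x,t)=\{a\}\text{ for some }x\}.
\]
For $0\le k\le d$, the \emph{$k$-skeleton} $S_k(t)$ consists of all convex combinations of at most $k+1$ points taken from a single set $V(x,t)$.
\end{DEF}

Thus $S_0(t)$ is the contact set $\{A_t=A_t^{**}\}$, and it contains $\Sigma_+(t)$. In three dimensions, $S_1(t)$ adds the labels lying in sheets and $S_2(t)$ adds those lying in filaments.

Vergassola, Dubrulle, Frisch and Noullez \cite{VDFN} proposed that the Devil's staircase picture, and the one-dimensional exponent for small masses, persist in higher dimensions; see also \cite{VB}. We formulate this picture in two parts. Here and below, $\dim$ is Hausdorff dimension.

\begin{CONJECTURE}\label{c:1}
If $0<H<1$, then $\dim\Sigma_+(t)=dH$ and $\rho_t$ is purely atomic.
\end{CONJECTURE}

\begin{CONJECTURE}\label{c:2}
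If $0<H<1$, then $N_{D,t}(m)$ grows with exponent $H$ as $m\to0$, whatever the value of $d$.
\end{CONJECTURE}

For comparison, the Press--Schechter heuristic \cite{PS} gives the exponent $1-(1-H)/d$. This equals $H$ only when $d=1$.

\subsection{Global assumptions and summary of results}
Fix $d\ge1$ and $H\in(-1,0)\cup(0,1)$. Let $\|\cdot\|_\nu$ be the $L^2$-based Sobolev norm of order $\nu=\frac d2+1+H$. We write $B(z,r)$ for a closed ball, and $B_R=B(0,R)$. We assume the following.
\begin{itemize}
\item[(A1)] $\Psi$ is a continuous Gaussian field on $\R^d$, and almost surely $\Psi(a)=o(|a|^2)$ as $|a|\to\infty$.
\item[(A2)] Each smooth $h$ supported in $B_R$ lies in the Cameron--Martin space of $\Psi$, with $\|h\|_{CM}\le C_R\|h\|_\nu$.
\item[(A3)] If $H>0$, then almost surely $\Psi\in C^{1,\beta}_{\rm loc}$ for every $\beta\in(0,H)$.
\end{itemize}
Stationarity and self-similarity are not required. Section \ref{ss:gauss} shows that the theorem below applies to the scale-invariant field.

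\begin{THEOREM}\label{t:main}
With probability one, the following statements hold for every $t>0$ and every nonempty bounded open set $D\subset\R^d$.
\begin{itemize}
\item[\textnormal{I.}] If $H>0$, then $\dim\Sigma_+(t)=dH$. More generally,
\[
\dim V(E,t)=H\dim E\qquad\text{for every }E\subset\R^d .
\]
\item[\textnormal{II.}] If $H>0$, then
\[
\dim S_k(t)=k+(d-k)H,\qquad 0\le k\le d .
\]
The map $X_t$ is constant near every label outside the null set $S_{d-1}(t)$, and $\rho_t$ is purely atomic.
\item[\textnormal{III.}]
\begin{itemize}
\item[\textnormal{(i)}] If $H>0$, then as $m\to0$,
\[
N_{D,t}(m)=m^{-H+o(1)},\qquad M_{D,t}(m)=m^{1-H+o(1)} .
\]
\item[\textnormal{(ii)}] If $H<0$, then $S_0(t)$ is locally finite, $\rho_t$ is purely atomic, and $D$ contains finitely many clusters.
\end{itemize}
\end{itemize}
\end{THEOREM}

\begin{REMARK}
The theorem proves Conjectures \ref{c:1} and \ref{c:2}, and it extends each part of Proposition \ref{p:known} to all dimensions. Since the exceptional event in part I does not depend on $E$, that part is a uniform dimension theorem in the sense of Kaufman \cite{Kaufman}. We do not identify the factors $m^{o(1)}$ in III(i), and we do not treat the borderline case $H=0$.
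\end{REMARK}

\begin{REMARK}
Several ingredients come from earlier work. For Burgers' equation, the convex envelope construction is classical; see \cite{Sinai,VDFN}. Our secant inequalities resemble the comparisons of \cite{LT}, which descend from the barycentric lemma of Brenier and Grenier \cite{BG}. Deriving a lower bound on dimension from H\"older continuity is Handa's argument \cite{Handa}. Cameron--Martin shifts are a familiar tool in persistence problems \cite{AD,Molchan}. The main new ingredient is Proposition \ref{p:many}, which bounds the probability of many simultaneous near-minimizers. It quantifies the almost sure uniqueness of a Gaussian minimizer \cite{KP}, and its form resembles Minami's estimate for random eigenvalues \cite{Minami}.
\end{REMARK}

\subsection{Outline of the paper}
Section \ref{s:prelim} contains the facts about convexity and Gaussian measures that we need. Sections \ref{s:reg}, \ref{s:skel} and \ref{s:mass} prove parts I, II and III of Theorem \ref{t:main}, in that order.

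In Section \ref{s:reg} we show that all minimizers attached to a spatial region of size $\zeta$ fit inside a bounded number of balls of radius about $\zeta^{1/H}$. Once this covering property is available, the arguments for $H>0$ are deterministic. Section \ref{s:skel} uses it at a single scale. Section \ref{s:mass} uses it at $d$ scales in succession, one for each width of a cluster.

\section{Preliminaries}\label{s:prelim}

\subsection{Convex envelopes}
In this subsection we fix $t>0$ and a realization of $\Psi$ with the properties in (A1) and (A3). We drop $t$ from the notation, as we will do whenever it is fixed. The first lemma is standard; compare \cite{KK} for (iii).

\begin{LEMMA}\label{l:env}
\begin{itemize}
\item[(i)] Each $V(x)$ is nonempty and compact, and $L(x)=\conv V(x)$. The sets $L(x)$ cover $\R^d$. If $D$ is bounded, then so are $V(D)$ and $\{x:L(x)\cap D\ne\emptyset\}$. For almost every $x$, the set $V(x)$ is a single point.
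\item[(ii)] $X$ is constant near each label outside $S_{d-1}$. If $|S_{d-1}|=0$, then $\rho$ is purely atomic.
\item[(iii)] If $H>0$, then $X$ is defined everywhere, $X^{-1}(\{x\})=L(x)$, and $X$ is locally $\beta$-H\"older for every $\beta\in(0,H)$.
\end{itemize}
\end{LEMMA}

\begin{proof}
(i) The function $A$ is continuous and superlinear, so $V(x)$ is nonempty and compact and $V(D)$ is bounded. Let $f(a)=A(a)-x\cdot a-c$, with $c$ chosen so that $\min f=0$. Then $f^{**}\ge0$, with equality on $\conv V(x)$. If $b\notin\conv V(x)$, choose an affine function $l$ that is negative on $V(x)$ and positive at $b$. On $\{l\ge0\}$ we have $f\ge c'(1+|a|)$ for some $c'>0$. Hence a small positive multiple of $l$ lies below $f$, and $f^{**}(b)>0$. This proves $L(x)=\conv V(x)$.

Next, $a\in L(x)$ means that $x$ is a subgradient of $A^{**}$ at $a$. Subgradients of a finite convex function exist everywhere and are locally bounded. Finally, the points of $V(x)$ are subgradients at $x$ of the Legendre transform of $A$, which is differentiable almost everywhere.

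(ii) By Carath\'eodory's theorem, a label in $L(x)\setminus S_{d-1}$ is interior to a $d$-simplex contained in $L(x)$. On the interior of $L(x)$ we have $X=x$. These interiors are disjoint, so only countably many are nonempty.

(iii) Let $a\in L(x)$ range over a bounded set, and write $a=\sum\theta_ia_i$ as a convex combination of points of $V(x)$. Since $\nabla A(a_i)=x$, for $|y|\le2$ we have
\[
A^{**}(a)+x\cdot y\le A^{**}(a+y)\le\sum\theta_iA(a_i+y)\le A^{**}(a)+x\cdot y+C|y|^{1+\beta}.
\]
Thus $A^{**}$ is differentiable at $a$, and $X(a)=x$. For $|y|\le1$ and a unit vector $e$, convexity gives
\[
|y|\,X(a+y)\cdot e\le A^{**}(a+y+|y|e)-A^{**}(a+y)\le |y|\,x\cdot e+C(2|y|)^{1+\beta}.
\]
The H\"older bound follows.
\end{proof}

For affinely independent points $b_0,\dots,b_k$ with $k\ge1$, let $T$ be the span of the vectors $b_j-b_0$, and define the \emph{thickness}
\[
\tau(b_0,\dots,b_k)=\min_{e\in T,\ |e|=1}\ \max_j|e\cdot(b_j-b_0)|>0 .
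\]
The next lemma says that two flat pieces of the envelope that nearly share a simplex have nearly the same secant slopes along it. The same argument underlies the rectifiability of the singular sets of convex functions \cite{AAC}.

\begin{LEMMA}\label{l:secant}
Let $O_j\ni b_j$, $0\le j\le k$, be sets of diameter at most $\tau/4$, where $\tau=\tau(b_0,\dots,b_k)$. Put
\[
Y=\{x:V(x)\cap O_j\ne\emptyset\text{ for all }j\}.
\]
If $0<\zeta'\le\zeta$, then any subset of $Y$ of diameter at most $\zeta$ can be covered by $C_d(\zeta/\zeta')^{d-k}$ sets of diameter at most $\zeta'$. If $k=d$, then $Y$ has at most one point.
\end{LEMMA}

\begin{proof}
Let $x,x'\in Y$ and $y=x-x'$. If $a\in V(x)$ and $a'\in V(x')$, adding the two minimality inequalities gives $y\cdot(a-a')\ge0$. Taking $a\in O_i$ and $a'\in O_j$, and then exchanging $i$ and $j$, we get
\[
|y\cdot(b_i-b_j)|\le\tfrac12\tau|y| .
\]
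So the component of $y$ in $T$ has length at most $|y|/2$. If $\pi$ is the orthogonal projection onto $T^\perp$, it follows that $|x-x'|\le2|\pi x-\pi x'|$. Since $T^\perp$ has dimension $d-k$, both claims follow.
\end{proof}

We describe the shape of a cluster at $x$ by $d$ numbers. Pick any $a_0(x)\in V(x)$. For $j=1,\dots,d$, let $a_j(x)$ be a point of $V(x)$ farthest from the affine hull of $a_0(x),\dots,a_{j-1}(x)$, and let $\ell_j(x)$ be its distance from that hull. Then $\ell_1\ge\dots\ge\ell_d>0$.

\begin{LEMMA}\label{l:shape}
We have $|L(x)|\le2^d\ell_1\cdots\ell_d$, and $\tau(a_0,\dots,a_k)\ge4^{-d}\ell_k$ for $1\le k\le d$.
\end{LEMMA}

\begin{proof}
Let $e_1,\dots,e_d$ be obtained from the vectors $a_j-a_0$ by the Gram--Schmidt process. By construction, $|e_i\cdot(a-a_0)|\le\ell_i$ for all $a\in V(x)$. This gives the first claim.

The $k\times k$ matrix $G_{ji}=e_i\cdot(a_j-a_0)/\ell_i$ is triangular, with unit diagonal and entries in $[-1,1]$. Forward substitution gives $|v|_\infty\le2^{k-1}|Gv|_\infty$. For a unit vector $e$ in the span of $e_1,\dots,e_k$, take $v_i=\ell_i\,e\cdot e_i$. Then $(Gv)_j=e\cdot(a_j-a_0)$ and $|v|_\infty\ge\ell_k/\sqrt k$, which gives the second claim.
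\end{proof}

\subsection{Gaussian shifts}\label{ss:gauss}
By the Cameron--Martin theorem \cite{Bog}, the law of $\Psi+h$ has density $\exp(Z-\frac12\|h\|_{CM}^2)$ with respect to the law of $\Psi$, where $Z$ is a centered Gaussian variable of variance $\|h\|_{CM}^2$. H\"older's inequality then gives, for every Borel set $\cE$ of continuous functions and every $p>1$,
\begin{equation}\label{e:CM}
\PP(\Psi\in\cE)\le\exp\Big(\frac{\|h\|_{CM}^2}{2(p-1)}\Big)\,\PP(\Psi-h\in\cE)^{1/p}.
\end{equation}

We will shift by plateaus and by rounded cones. Fix a smooth $\varphi:\R^d\to[0,1]$ that equals $1$ on $B_1$ and is supported in $B_2$.

\begin{LEMMA}\label{l:cost}
Let $R\ge1$, $0<\e\le r\le2R$ and $w(a)=\varphi(a/r)\sqrt{\e^2+|a|^2}$. Then
\[
\|\varphi(\cdot/r)\|_\nu\le Cr^{-1-H},\qquad \|w\|_\nu\le C\max\{1,\e^{-H}\},
\]
with $C=C(d,H,R)$. Moreover, $w$ is Lipschitz with constant $\kappa=1+3\|\nabla\varphi\|_\infty$.
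\end{LEMMA}

\begin{proof}
Suppose $v$ is supported in a ball of radius $2\ell\le 16R$, and $|\partial^\alpha v|\le C\ell^{-|\alpha|}$ for $|\alpha|\le\lceil\nu\rceil$. By scaling, $\|v\|_\nu\le C\ell^{d/2-\nu}=C\ell^{-1-H}$. This proves the first bound. A dyadic partition of unity writes $w$ as a sum of terms $\ell v_\ell$, with $v_\ell$ as above and $\ell=2^n\e\le4r$, $n\ge0$. Summing $C\ell^{-H}$ gives the second bound. The Lipschitz bound follows from the product rule.
\end{proof}

We close this section by checking the assumptions for scale-invariant data. Let $W$ be white noise on $\R^d$ and set
\[
\Psi_H(a)=\int k_a\,\mathrm{d}W,\qquad
\widehat{k_a}(\xi)=\big(e^{-ia\cdot\xi}-1+ia\cdot\xi\,\mathbf 1_{H>0}\big)|\xi|^{-\nu}.
\]
The kernels $k_a$ are real and square integrable. For $H>0$, the increments of $\nabla\Psi_H$ have variance $c|a-b|^{2H}$. For $H<0$, those of $\Psi_H$ have variance $c|a-b|^{2+2H}$. Kolmogorov's criterion gives continuity and (A3). Since $\sup_{B_R}|\Psi_H|$ has the law of $R^{1+H}\sup_{B_1}|\Psi_H|$, the Borel--Cantelli lemma gives (A1).

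Shifting $W$ by $(-\Delta)^{\nu/2}h$ shifts $\Psi_H(a)$ by $h(a)-h(0)-a\cdot\nabla h(0)\mathbf 1_{H>0}$. The subtracted coefficients are bounded by $C\|h\|_\nu$, by Sobolev embedding. So (A2) holds once we add to $\Psi_H$ an independent affine function with standard Gaussian coefficients. This addition only translates the variable $x$ at each time, and therefore Theorem \ref{t:main} applies to $\Psi_H$ itself.

\section{The regular labels}\label{s:reg}

Exact minimizers can jump when $(x,t)$ moves, so we replace them by a stable notion. Given $R\ge1$, $\eta>0$ and $f\in C(B_R)$, let
\[
E_\eta(f)=\{b\in B_R:\ f(a)\ge f(b)-\eta|a-b|\ \text{ for all }a\in B_R\}.
\]
These are the points from which every secant has slope at least $-\eta$, as in Ekeland's variational principle \cite{Ekeland}. If $f-f'$ is $\eta$-Lipschitz, then $E_\eta(f)$ contains every minimizer of $f'$.

\subsection{The discrete setting}
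The following estimate is the source of all our upper bounds.

\begin{PROP}\label{p:many}
Fix $R,\Lambda\ge1$, an integer $k\ge1$ and $\delta\in(0,1)$. There is a constant $C$ with the following property. Let $g\in C(B_R)$ be deterministic, let $0<\s\le1$ and $\s'\ge\s$, and suppose $0<\eta\le\Lambda\min\{1,\s^H\}$. Put
\[
\theta=\eta\max\{\s^{-H},(\s')^{-H}\}.
\]
Then the probability that $E_\eta(\Psi+g)$ contains $k+1$ points with mutual distances in $[\s,\s']$ is at most $C\s^{-\delta}\theta^{k-\delta}$.
\end{PROP}

The proof perturbs a function having $k+1$ such points in two ways. Small cones turn the points into well-localized local minima, so that their positions can be recovered from the perturbed function. Plateaus of variable height then destroy the near-ties between these minima.

We begin by discretizing the labels. In this subsection, constants may depend on $d,H,R,\Lambda,k,\delta$ and the constants in (A2). Put
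\[
c_0=8^{-2k-1},\qquad \e=c_0\s/4,
\]
and let $\cZ$ be a maximal $\e$-separated subset of $B_R$. Call $z=(z_0,\dots,z_k)\in\cZ^{k+1}$ \emph{admissible} if its mutual distances lie in $[\s/2,2\s']$. For such $z$, define the closed set
\[
\cE_z=\{f\in C(B_R):\ E_\eta(f)\cap B(z_j,\e)\ne\emptyset\ \text{ for }0\le j\le k\}.
\]

For $1\le j\le k$, let $s_j=\min_{i<j}|z_j-z_i|$. The $k+1$ intervals $(8^{-2n-2}s_j,8^{-2n}s_j)$, $0\le n\le k$, are disjoint, so one of them contains none of the $k$ distances $|z_i-z_j|$, $i\ne j$. We can therefore fix $r_j$ with
\begin{equation}\label{e:rj}
2\e\le c_0s_j\le r_j\le s_j/8,\qquad |z_i-z_j|\notin(r_j/8,8r_j)\quad\text{for all }i .
\end{equation}
Put $r_0=2R$, and for $0\le j\le k$ define
\[
\varphi_j(a)=\varphi\Big(\frac{a-z_j}{r_j}\Big),\qquad w_j(a)=\varphi_j(a)\sqrt{\e^2+|a-z_j|^2}.
\]
These cutoffs have two properties:
\begin{equation}\label{e:nest}
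\varphi_i=0\text{ on }B(z_j,\e)\ \text{ if }i>j;\qquad
\varphi_i\text{ is constant on }B(z_j,r_j)\ \text{ if }1\le i\le j .
\end{equation}
The first holds because $|z_i-z_j|\ge s_i\ge8r_i$. For the second, let $1\le i<j$, so that $r_j\le|z_i-z_j|/8$. By \eqref{e:rj}, either $|z_i-z_j|\le r_i/8$ or $|z_i-z_j|\ge8r_i$. Accordingly, $B(z_j,r_j)$ either lies in $B(z_i,r_i)$ or misses $B(z_i,2r_i)$.

Finally, define $\Gamma_j=2(1+\kappa\sum_{i<j}\Gamma_i)$ recursively, starting from $\Gamma_0=2$, and set
\[
h_{z,\lambda}=\eta\sum_{j=0}^k\Gamma_jw_j+\sum_{j=1}^k\lambda_j\varphi_j,
\qquad \lambda\in Q_z:=\prod_{j=1}^k[0,s_j^{1+H}].
\]
These functions are smooth and supported in $B_{5R}$. Lemma \ref{l:cost}, assumption (A2) and the bound on $\eta$ give
\begin{equation}\label{e:cheap}
\|h_{z,\lambda}\|_{CM}\le C .
\end{equation}

The heart of the matter is a deterministic count.

\begin{LEMMA}\label{l:count}
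For every $F\in C(B_R)$,
\[
\sum_{z\ \mathrm{admissible}}\frac{|\{\lambda\in Q_z:\ F-h_{z,\lambda}\in\cE_z\}|}{|Q_z|}\le C\theta^k\log^k(2/\s).
\]
\end{LEMMA}

We first deduce the proposition, and then return to the lemma.

\begin{proof}[Proof of Proposition \ref{p:many}]
We may assume $\theta\le1$. Let $P_z=\PP(\Psi+g\in\cE_z)$. The probability to be estimated is at most $\sum_zP_z$, and this sum has at most $C\s^{-d(k+1)}$ terms. By \eqref{e:CM} and \eqref{e:cheap},
\[
P_z^p\le C_p\,\PP(\Psi+g-h_{z,\lambda}\in\cE_z)\qquad\text{for all }\lambda\in Q_z .
\]
Average over $\lambda$, sum over $z$, and apply Fubini's theorem and Lemma \ref{l:count} with $F=\Psi+g$. This gives $\sum_zP_z^p\le C_p\theta^k\log^k(2/\s)$. By H\"older's inequality,
\[
\sum_zP_z\le C_p\,\s^{-d(k+1)(1-1/p)}\,\theta^{k/p}\log^{k/p}(2/\s).
\]
Choose $p>1$ so that $k/p\ge k-\delta$ and $d(k+1)(1-1/p)\le\delta/2$.
\end{proof}

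\begin{proof}[Proof of Lemma \ref{l:count}]
For $y\in\cZ$, write $\mu_y(f)$ for the minimum of $f$ over $B(y,\e)\cap B_R$.

\textbf{Step 1.} We show that each term of the sum is at most $(8\theta)^k$. Let $f\in\cE_z$, and choose $a_j\in E_\eta(f)\cap B(z_j,\e)$. For $i\ne j$,
\[
\mu_{z_i}(f)\ge f(a_j)-\eta(|z_i-z_j|+2\e)\ge\mu_{z_j}(f)-2\eta|z_i-z_j| .
\]
For each $j\ge1$, fix $j'<j$ with $|z_j-z_{j'}|=s_j$. We obtain
\begin{equation}\label{e:tie}
|\mu_{z_j}(f)-\mu_{z_{j'}}(f)|\le2\eta s_j,\qquad 1\le j\le k .
\end{equation}

Now take $f=F-h_{z,\lambda}$. By \eqref{e:nest}, each $\varphi_i$ with $i\ge1$ is constant on $B(z_j,\e)$ and on $B(z_{j'},\e)$. Both constants vanish if $i>j$, and they are $1$ and $0$ if $i=j$. Hence $\mu_{z_j}(f)-\mu_{z_{j'}}(f)$ equals $-\lambda_j$ plus a quantity that does not depend on $\lambda_j,\dots,\lambda_k$. Given $\lambda_1,\dots,\lambda_{j-1}$, condition \eqref{e:tie} thus confines $\lambda_j$ to an interval of length $4\eta s_j$. The term indexed by $z$ is therefore at most
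\[
\prod_{j=1}^k\frac{4\eta s_j}{s_j^{1+H}}\le(8\theta)^k .
\]

\textbf{Step 2.} Call $y\in\cZ$ an \emph{$r$-pit} if
\[
F(a)>\mu_y(F)\qquad\text{for all }a\in B_R\text{ with }4\e\le|a-y|\le r .
\]
We claim that if the term indexed by $z$ is nonzero, then each $z_j$ is an $r_j$-pit.

Write $F=f+h_{z,\lambda}$ with $f\in\cE_z$ and $\lambda\in Q_z$, and choose $a_j$ as in Step 1. Let $a\in B_R$ satisfy $4\e\le|a-z_j|\le r_j$. We estimate $F(a)-F(a_j)$ term by term, using \eqref{e:nest}.
\begin{itemize}
\item The cones and plateaus with index $i>j$ are nonnegative and vanish at $a_j$.
\item The plateaus with index $i\le j$ take the same value at $a$ and $a_j$.
\item The function $f$ and the cones with index $i<j$ together contribute at least $-\eta(1+\kappa\sum_{i<j}\Gamma_i)|a-a_j|=-\frac12\eta\Gamma_j|a-a_j|$.
\end{itemize}
Adding the cone with index $j$, we find
\[
F(a)-F(a_j)\ge\eta\Gamma_j\Big(|a-z_j|-\sqrt2\,\e-\tfrac12(|a-z_j|+\e)\Big)\ge\eta\Gamma_j\big(\tfrac32-\sqrt2\big)\e>0 .
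\]
Since $F(a_j)\ge\mu_{z_j}(F)$, the claim follows.

\textbf{Step 3.} We count the nonzero terms. Two $r$-pits $y,y'$ cannot satisfy $5\e\le|y-y'|\le r-\e$, since then each of $\mu_y(F)$ and $\mu_{y'}(F)$ would exceed the other. So if $r\ge2\e$, the $r$-pits in a ball of radius $r/4$ lie within $5\e$ of one another. As $\cZ$ is $\e$-separated, there are at most $C_d$ of them.

In particular, there are at most $C$ choices for the $2R$-pit $z_0$. Suppose $z_0,\dots,z_{j-1}$ have been chosen, and suppose $s\le s_j<2s$, where $s=2^{n-1}\s$ for some $n\ge0$. By Step 2 and \eqref{e:rj}, $z_j$ is a $c_0s$-pit within distance $2s$ of an earlier point. Since $c_0s\ge2\e$, this leaves at most $C$ choices for each $n$, and there are at most $C\log(2/\s)$ values of $n$. Hence at most $C\log^k(2/\s)$ terms are nonzero. Together with Step 1, this proves the lemma.
\end{proof}

\subsection{The continuum setting}
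We now pass from one function $g$ to all positions and times. Let $g_{x,t}(a)=|a-x|^2/2t$, so that $V(x,t)$ is the set of minimizers of $\Psi+g_{x,t}$. For $R\in\N$ and $0<\zeta\le1$, choose a $\zeta$-net $\mathcal N_\zeta$ of $B_R\times[1/R,R]$ with at most $C\zeta^{-d-1}$ points. On this parameter set, $\nabla g_{x,t}(a)=(a-x)/t$ is Lipschitz in $(x,t)$, uniformly for $a\in B_R$. Consequently there is $\Lambda=\Lambda(R)\ge1$ such that, whenever $U\subset B_R$, $\diam U\le\zeta$ and $t\in[1/R,R]$,
\begin{equation}\label{e:net}
V(U,t)\cap B_R\subset E_{\Lambda\zeta}(\Psi+g_{x',t'})\qquad\text{for some }(x',t')\in\mathcal N_\zeta .
\end{equation}

\begin{THEOREM}[Covering property]\label{t:cover}
Let $H>0$. Almost surely, for every $t>0$, every bounded set $D$ and every $\gamma>H$, there is a finite $K$ with the following property. If $\s>0$, $U\subset D$ and $\diam U\le\s^\gamma$, then $V(U,t)$ can be covered by $K$ sets of diameter at most $\s$.
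\end{THEOREM}

\begin{proof}
Fix $R\in\N$ and a rational $\gamma>H$. Let $\s=2^{-n}$ and $\zeta=\s^\gamma$. Apply Proposition \ref{p:many} at each point of $\mathcal N_\zeta$, with $\eta=\Lambda\zeta$, $\s'=2R$ and $\delta=\frac12$. The probability that one of the sets on the right of \eqref{e:net} contains $k+1$ points at mutual distances at least $\s$ is bounded by
\[
C\s^{-\gamma(d+1)-\frac12+(\gamma-H)(k-\frac12)} .
\]
Choose $k$ so that the exponent is positive. By the Borel--Cantelli lemma, almost surely, for all large $n$, each of these sets is covered by $k$ balls of radius $2^{-n}$. We intersect these events over all $R$ and all rational $\gamma>H$.

Given $t$ and $D$, take $R$ so large that $t\in[1/R,R]$ and $D\cup V(D,t)\subset B_R$. For rational $\gamma$ and small $\s$, the conclusion follows from \eqref{e:net} after rounding $\s$ up to a power of $2$ and subdividing the balls. For the remaining values of $\s$, it follows from the boundedness of $V(D,t)$. An irrational $\gamma$ is handled by choosing a rational exponent in $(H,\gamma)$.
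\end{proof}

\begin{proof}[Proof of part \textnormal{I} of Theorem \ref{t:main}]
By countable stability of Hausdorff dimension, we may assume $E$ is bounded. Let $\gamma>H$ and $q>\dim E$. Cover $E$ by subsets of diameter at most $\zeta_i>0$, with $\sum\zeta_i^q$ arbitrarily small. Theorem \ref{t:cover} yields a cover of $V(E)$ in which the $\gamma q$-th powers of the diameters sum to at most $K\sum\zeta_i^q$. Thus $\dim V(E)\le\gamma q$, and so $\dim V(E)\le H\dim E$.

Conversely, $E=X(V(E))$, and $X$ is locally $\beta$-H\"older for all $\beta<H$. Hence $\dim V(E)\ge H\dim E$.

Finally, $\Sigma_+=V(E_0)$, where $E_0$ is the set of $x$ for which $V(x)$ is a single point. By Lemma \ref{l:env}(i), $E_0$ has full measure, so $\dim\Sigma_+=dH$.
\end{proof}

The same estimate also identifies the clusters as polytopes, for either sign of $H$.

\begin{COROL}
Almost surely, every $V(x,t)$ has at most $d+2$ points. For each fixed $t$, almost surely every cluster $L(x,t)$ is a $d$-simplex.
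\end{COROL}

\begin{proof}
Fix $R$ and $\s$. By \eqref{e:net} and Proposition \ref{p:many} with $k=d+2$ and $\delta=\frac12$, the event that some $V(x,t)\cap B_R$, with $(x,t)\in B_R\times[1/R,R]$, contains $d+3$ points at mutual distances at least $\s$ has probability at most $C\zeta^{-d-1}\zeta^{d+3/2}$ for all small $\zeta$. Let $\zeta\to0$, and take a countable union over $R$ and $\s$. For fixed $t$, a net with $C\zeta^{-d}$ points suffices, and we take $k=d+1$.
\end{proof}

\section{Concentration of mass in point clusters}\label{s:skel}

In this section we prove part II of Theorem \ref{t:main}. We assume $H>0$, and we fix $t>0$ and a realization for which Theorem \ref{t:cover} holds. Since $S_0=V(\R^d)$ and $S_d=\R^d$, only the cases $1\le k\le d-1$ of the dimension formula remain.

\subsection{Covering the skeleta}

\begin{PROP}\label{p:up}
For $1\le k\le d-1$, we have $\dim S_k\le k+(d-k)H$.
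\end{PROP}

\begin{proof}
Each point of $S_k\setminus S_0$ lies in a simplex whose $j+1$ vertices, for some $1\le j\le k$, are affinely independent points of a single $V(x)$. By Lindel\"of's theorem, the affinely independent $(j+1)$-tuples are covered by countably many products $O_0\times\dots\times O_j$ of open balls satisfying the hypothesis of Lemma \ref{l:secant}. Fix one such product, the corresponding set $Y$, and a ball $D$. It suffices to bound the dimension of the union $S$ of all $j$-simplices with vertices in a single $V(x)$, $x\in Y\cap D$.

Let $\gamma>H$ and let $\s$ be small. By Lemma \ref{l:secant}, $Y\cap D$ is a union of $C\s^{-\gamma(d-j)}$ sets $U$ of diameter at most $\s^\gamma$. By Theorem \ref{t:cover}, the simplices arising from one such $U$ lie in the $\s$-neighborhoods of $K^{j+1}$ simplices of dimension at most $j$, with vertices in the bounded set $V(D)$. Each of these neighborhoods is covered by $C\s^{-j}$ balls of radius $\s$. Therefore $\dim S\le j+\gamma(d-j)$. Let $\gamma\downarrow H$, and note that $j+H(d-j)$ increases with $j$.
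\end{proof}

In every dimension we now have $\dim S_{d-1}\le d-1+H<d$. By Lemma \ref{l:env}(ii), $X$ is locally constant off a null set and $\rho$ is purely atomic. This completes the proof of Conjecture \ref{c:1}.

\subsection{Slicing the skeleta}

\begin{PROP}\label{p:low}
For $1\le k\le d-1$, we have $\dim S_k\ge k+(d-k)H$.
\end{PROP}

\begin{proof}
For $y\in\R^k$, let $P_y=\{y\}\times\R^{d-k}$. Let $\pi$ be the projection onto the last $d-k$ coordinates.

\textbf{Step 1.} We show that $\pi X$ maps $S_k\cap P_y$ onto $\R^{d-k}$. Given $\xi\in\R^{d-k}$, the minimizers of $A^{**}(a)-\xi\cdot\pi a$ on $P_y$ form a nonempty compact convex set. Let $b$ be one of its extreme points, and put $x=X(b)$. Then $\pi x=\xi$. Every point of $L(x)\cap P_y$ is also such a minimizer, so $b$ is an extreme point of $L(x)\cap P_y$.

By Carath\'eodory's theorem, $b$ lies in the relative interior of a simplex with vertices in $V(x)$. If this simplex had dimension greater than $k$, its intersection with $P_y$ would contain a segment centered at $b$. This is impossible, so $b\in S_k$.

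\textbf{Step 2.} By Step 1 and Lemma \ref{l:env}(iii), $\dim(S_k\cap P_y)\ge(d-k)H$ for every $y$. We use the slicing inequality for Hausdorff measures \cite[Theorem 7.7]{Mattila}:
\[
\int^*_{\R^k}\mathcal H^q(S_k\cap P_y)\,\mathrm{d}y\le C\,\mathcal H^{q+k}(S_k).
\]
The left side is infinite for $0<q<(d-k)H$, and the proposition follows.
\end{proof}

\section{Exponent-dependent behavior: the number of small clusters}\label{s:mass}

It remains to prove part III of Theorem \ref{t:main}. In the first two subsections we keep the setting of Section \ref{s:skel}, fix a nonempty bounded open set $D$, and write $N=N_{D,t}$ and $M=M_{D,t}$. Constants there may depend on the realization, on $t$ and $D$, and on the auxiliary exponents, but not on any small scale.

\subsection{Continuous velocities: the upper bound}
We first count the clusters of a given shape. The bound depends only on the product of the widths, which explains why the final exponent does not involve $d$.

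\begin{PROP}\label{p:shape}
Let $\gamma>H$ and $r_1\ge\dots\ge r_d>0$. Let $\mathcal X$ be the set of positions $x\in D$ of clusters with $r_j\le\ell_j(x)<2r_j$ for all $j$. Then
\[
\#\mathcal X\le C(r_1\cdots r_d)^{-\gamma}.
\]
\end{PROP}

\begin{proof}
We may assume $r_1\le\diam V(D)$, since otherwise $\mathcal X$ is empty. Let $n_k$ be the least number of sets of diameter at most $r_k^\gamma$ needed to cover $\mathcal X$. Then $n_1\le Cr_1^{-\gamma d}$.

Let $U\subset\mathcal X$ have diameter at most $r_k^\gamma$. By Theorem \ref{t:cover} and a further subdivision, $V(U)$ is covered by $C$ sets of diameter at most $4^{-d-1}r_k$. Split $U$ into at most $C^{k+1}$ parts, according to which of these sets contain $a_0(x),\dots,a_k(x)$. By Lemma \ref{l:shape}, each such tuple has thickness at least $4^{-d}r_k$. So Lemma \ref{l:secant} applies to each nonempty part, with $b_j=a_j(x)$ for any one of its points $x$. It gives
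\[
n_{k+1}\le Cn_k\Big(\frac{r_k}{r_{k+1}}\Big)^{\gamma(d-k)}\quad\text{for }k<d,
\qquad \#\mathcal X\le Cn_d .
\]
Multiply these inequalities. The total exponent of $r_j$ is $\gamma(d-j)-\gamma(d-j+1)=-\gamma$.
\end{proof}

Consider a cluster in $D$ of mass greater than $m\in(0,1)$, and round each of its widths $\ell_j$ down to a power of $2$, called $r_j$. Lemma \ref{l:shape} gives $r_1\cdots r_d\ge4^{-d}m$. The widths are bounded above, so each $r_j$ lies in $[cm,C]$, and there are at most $C\log^d(2/m)$ possible shapes. Summing Proposition \ref{p:shape} over them, and absorbing the logarithm into the arbitrary exponent, we obtain
\begin{equation}\label{e:Nup}
N(m)\le Cm^{-\gamma},\qquad M(m)\le\int_0^mN(m')\,\mathrm{d}m'\le Cm^{1-\gamma}
\end{equation}
for every $\gamma\in(H,1)$.

\subsection{Continuous velocities: the lower bound}
The second inequality in \eqref{e:Nup} says that light clusters hold little mass. Since every ball must receive a definite amount of mass, many balls must contain a heavier cluster.

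\begin{proof}[Proof of part \textnormal{III(i)} of Theorem \ref{t:main}]
Let $0<\beta<H<\gamma<1$.

\textbf{Step 1.} For small $\zeta$, the set $D$ contains $n\ge c\zeta^{-d}$ disjoint balls $B(x_i,\zeta)$. Choose $b_i\in V(x_i)$. By Lemma \ref{l:env}(iii), $X$ maps $B(b_i,c\zeta^{1/\beta})$ into $B(x_i,\zeta)$. Hence
\[
\rho(B(x_i,\zeta))\ge c\zeta^{d/\beta}.
\]

\textbf{Step 2.} Suppose that at least half of these balls contain no cluster heavier than $m$. Since $\rho$ is purely atomic, it follows that $M(m)\ge c\zeta^{d(1-\beta)/\beta}$. This contradicts \eqref{e:Nup} if $\zeta$ is defined by $\zeta^{d(1-\beta)/\beta}=C_1m^{1-\gamma}$ with $C_1$ large. For this choice of $\zeta$ and all small $m$, we conclude that
\[
N(m)\ge n/2\ge c\,m^{-\beta(1-\gamma)/(1-\beta)} .
\]
Letting $\beta$ and $\gamma$ tend to $H$, and recalling \eqref{e:Nup}, we get $N(m)=m^{-H+o(1)}$. This is Conjecture \ref{c:2}.

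\textbf{Step 3.} For any $\delta>0$, Step 2 gives
\[
M(m)\ge m^{1+\delta}\big(N(m^{1+\delta})-N(m)\big)=m^{(1+\delta)(1-H)+o(1)} .
\]
Together with \eqref{e:Nup}, this proves $M(m)=m^{1-H+o(1)}$.
\end{proof}

\subsection{Distributional velocities: finitely many clusters}
When $H<0$, the quantity $\theta$ in Proposition \ref{p:many} becomes small at short distances even if $\eta$ is held fixed. Near-minimizers therefore cannot accumulate.

\begin{proof}[Proof of part \textnormal{III(ii)} of Theorem \ref{t:main}]
Fix $R\in\N$ and put $\eta=\Lambda=2R^2$. For $x\in B_R$ and $t\ge1/R$, the function $g_{x,t}$ is $\eta$-Lipschitz on $B_R$, so
\[
V(x,t)\cap B_R\subset E_\eta(\Psi).
\]
Apply Proposition \ref{p:many} with $g=0$, $k=1$, $\s=2^{-n}$, $\s'=2\s$ and $\delta=|H|/4$. The probability that $E_\eta(\Psi)$ contains two points at a distance in $[2^{-n},2^{1-n}]$ is at most $C2^{-n|H|/2}$. By the Borel--Cantelli lemma, the distances between distinct points of $E_\eta(\Psi)$ are almost surely bounded below, so this set is finite.

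Taking all $R\in\N$, we find that almost surely $V(D,t)$ is finite for every bounded $D$ and every $t>0$. By Lemma \ref{l:env}(i), $S_0(t)$ is locally finite. Hence $S_{d-1}(t)$ is a countable union of simplices of dimension less than $d$, and $\rho_t$ is purely atomic by Lemma \ref{l:env}(ii). Finally, distinct clusters have disjoint interiors, so the clusters in $D$ correspond to distinct subsets of the finite set $V(D,t)$.
\end{proof}

\end{document}
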